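\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{mainthm}{Theorem}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Fb}{\overline{\mathbb F}_p}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\PP}{\mathbb P^1}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Expanders formed from Jonqui\`eres transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the reductions modulo primes of a finitely generated group of birational maps of the plane that preserve a pencil of lines. We assume that the degrees are unbounded, so that the action is not linear in any coordinates, and that the action on the pencil is not virtually solvable. We prove superstrong approximation for every such group: the number of small eigenvalues of its Schreier graph modulo $p$ is bounded independently of $p$. In the absence of invariant curves of small degree, the graphs are expanders. The proof lifts a twisted Laplacian to the Cayley graph of $SL_2(\F_p)$ and controls its holonomy by counting singular fibres.
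\end{abstract}

\subjclass[2020]{Primary 05C48; Secondary 11T23; 14E07; 20F65.}
\keywords{Superstrong approximation, expander, Cremona group, Jonqui\`eres transformation, twisted Laplacian.}

\maketitle

\section{Introduction}

The superstrong approximation theorem of Bourgain and Gamburd \cite{BG}, which builds on work of Helfgott \cite{H}, says that a finite set generating a Zariski dense subgroup of $SL_2(\Z)$ gives a family of expanders when it is reduced modulo primes. Salehi Golsefidy and Varj\'u \cite{SV} extended this to all linear groups over $\Q$ whose Zariski closure has perfect identity component. See also Zhang \cite{Z} for recent work on growing generating sets.

The corresponding problem for nonlinear actions is largely open. Bourgain, Gamburd and Sarnak \cite{BGS} raised it for the Markoff surface. In dimension at least three, Caprace and Kassabov \cite{CK} obtained expanders from groups of polynomial automorphisms by the methods of property (T). In the plane that property is of no help, since by a theorem of Cantat \cite{C} an infinite Kazhdan group of birational maps is conjugate into $PGL_3$.

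In this article we solve the problem, for prime moduli, for the nonlinear groups that preserve a pencil of lines. These consist of \emph{Jonqui\`eres transformations}
$$\g(x,y)=(g_\g x,\ A_\g(x)y),\qquad g_\g\in PGL_2(\Q),\quad A_\g\in PGL_2(\Q(x)).$$
We call a group $\G=\langle s_1,\dots,s_r\rangle$ of such maps \emph{admissible} if its base group $\{g_\g:\g\in\G\}$ is not virtually solvable and the degrees of the $A_\g$ are unbounded. The first condition is needed for expansion even on the $x$-line. If the second fails, then $\G$ lies in an algebraic group and the question belongs to the linear theory.

Let $p$ be a large prime and $V_p=\PP(\F_p)\times\PP(\F_p)$. Each $s_i$ permutes $V_p$, with the convention that $A_{s_i}(x)$ is the identity at the boundedly many $x$ where it degenerates. The Laplacian of the resulting graph is $\Delta_p=\sum_i(2-s_i-s_i^{-1})$.

Three features separate this setting from the linear one. First, the finite groups generated modulo $p$ have more than polynomial size, so the Bourgain--Gamburd method does not apply to them directly. Second, $\G$ typically maps isomorphically onto its base group. Then no element moves points only along the fibres, and the relations that mix the fibres appear only modulo $p$. Third, there may be invariant curves whose degree depends on $p$.

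We prove two theorems. The first requires no further hypothesis.

\begin{mainthm}\label{T1}
Let $\G$ be admissible. There are $\epsilon,C>0$ such that, for every large prime $p$, at most $C$ eigenvalues of $\Delta_p$, counted with multiplicity, are less than $\epsilon$.
\end{mainthm}

A \emph{section} is the graph of a morphism $\PP\to\PP$. Maps of the form $(gx,f(x)^2y)$ fix the sections $y=0$ and $y=\infty$, and preserve the quadratic character of $y$. Our second theorem shows that large sets can fail to expand only when there is such a pair of sections.

\begin{mainthm}\label{T2}
Let $\G$ be admissible, and suppose that it preserves no unordered pair of distinct sections over $\Qb$. There is an $\epsilon>0$ such that the following hold for every large prime $p$.
\begin{enumerate}
\item Every $Y\subset V_p$ with $2p\le|Y|\le|V_p|/2$ is joined to its complement by at least $\epsilon|Y|$ edges.
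\item If the reduction of $\G$ fixes no section of degree at most $(\log p)^2$, then the second smallest eigenvalue of $\Delta_p$ is at least $\epsilon$.
\end{enumerate}
\end{mainthm}

\noindent For instance, the $4$-regular graphs on $V_p$ defined by
\begin{equation}\label{example}
s(x,y)=\Big(x+2,\ x+\frac1y\Big),\qquad t(x,y)=\Big(\frac{x}{2x+1},\ y\Big)
\end{equation}
form a family of expanders for large $p$. Our results do not cover groups without an invariant pencil, such as the Markoff group, or composite moduli.

We regard $\Delta_p$ as a Laplacian on $\PP(\F_p)$ twisted by a unitary cocycle. The closest earlier results that we know concern extensions of expanding groups: the semidirect products of Alon, Lubotzky and Wigderson \cite{ALW}, where the twist is random, and the affine groups of Lindenstrauss and Varj\'u \cite{LV}, where it is linear. Our passage to $SL_2(\F_p)$ is a form of the multiplicity argument of Sarnak and Xue \cite{SX}. We also use the action of Jonqui\`eres maps on a product of trees, as in Lonjou, Przytycki and Urech \cite{LPU}, and we treat singular fibres like the lamps of a lamplighter walk \cite{KV}. The use of polynomial identities to escape from subgroups follows Breuillard, Green, Guralnick and Tao \cite{BGGT}.

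Section~\ref{prelim} fixes notation and records the results we quote. In Section~\ref{growth} we show that a random word creates singular fibres at a linear rate, also modulo $p$. Section~\ref{curves} applies this to the action on curves, and Section~\ref{loops} bounds the twisted Laplacian in terms of random loops. The two theorems are proved in Section~\ref{proofs}, and the example \eqref{example} is treated in Section~\ref{ex}.

\section{Preliminaries}\label{prelim}

\subsection{General notation}
We write $\g x$ for $g_\g x$, so that $A_{\g\delta}(x)=A_\g(\delta x)A_\delta(x)$. Represent $A_\g$ by a matrix of coprime binary forms. Let $\deg\g$ be their degree, and let $\ell_x(\g)$ be the order of vanishing of the determinant at $x$. Then $\deg$ is subadditive and $\sum_x\ell_x(\g)=2\deg\g$. We call $\g$ \emph{singular} at $x$ if $\ell_x(\g)>0$. These definitions apply over any field.

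Given generators $s_1,\dots,s_r$, let $F$ be the free group on them. The \emph{letters} are the $s_i^{\pm1}$, and $\Sigma\subset\PP(\Qb)$ is the finite set where some letter is singular. We consider the walk $w_n=\sigma_n\cdots\sigma_1$, whose independent steps are the identity with probability $\frac12$ and a uniformly chosen letter otherwise. In a unitary representation of $F$ we put
$$T=\E\,\sigma_1,\qquad \cE(f)=\sum_i\|s_if-f\|^2=4r\,\langle(1-T)f,f\rangle.$$
Note that $0\le T\le1$.

Throughout, $p$ is a large prime and $H=(\log p)^2$. We fix a place of $\Qb$ above $p$ and write $\bar x$ for the reduction of $x$. Constants may depend on the generators but not on $p$. A \emph{modification} is an action of $F$ on $V_p$ obtained by replacing the fibre maps of the generators, over $O(H)$ values of $x$, by other elements of $PGL_2(\F_p)$. In a modification, a word $w$ of length $n$ has fibre map $A_w(x)$ for all but $O(nH)$ values of $x$.

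\subsection{Expansion in the base}
We call an admissible group \emph{special} if the $g_{s_i}$ are given with lifts to $SL_2(\Q)$. We then write $\tilde g_w$ for the image of $w\in F$ in $G=SL_2(\F_p)$. The lifts generate a Zariski dense group. So by \cite{BG} and \cite[Theorem 1]{SV} there is a $\rho<1$ such that $\|T\|\le\rho$ on the functions of mean zero on $G$, and hence on any transitive $G$-set. Each orbit of $G$ on $\PP(\Fb)$ has more than $p$ points. Therefore
\begin{gather}
\Pr(w_lx=x')\le\rho^l+1/p\qquad (x,x'\in\PP(\Fb)),\label{hit}\\
\frac1{2|G|}\le\Pr(\tilde g_{w_n}=g)\le\frac2{|G|}\qquad (g\in G,\ n\ge C_0\log p).\label{mix}
\end{gather}

The next lemma lets us pass to subgroups and to modifications.

\begin{lem}\label{compare}
Let $\cE$ be the form on $\ell^2(V_p)$ attached to an admissible group $\G$. Let $\cE'$ be the form attached to a modification of the action of a fixed finitely generated subgroup. Then
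$$\cE'(f)\ll\cE(f)+Hp^{-1}\|f\|^2.$$
\end{lem}

\begin{proof}
Commutators in $PGL_2(\Q)$ lift to $SL_2(\Q)$, so the graphs of $\G$ on $\PP(\F_p)$ are expanders. Put $f_x=f(x,\cdot)$. The function $x\mapsto\|f_x\|$ has energy at most $\cE(f)$, so it is within $O(\cE(f)^{1/2})$ of its mean. Thus
$$\sum_{x\in E}\|f_x\|^2\ll\cE(f)+|E|p^{-1}\|f\|^2$$
for every set $E$. Each new generator acts as a fixed word in the permutations $s_i$, except on $O(H)$ fibres. The lemma follows from the triangle inequality.
\end{proof}

\subsection{Measures on the fibre group}
The following is a standard application of the Bourgain--Gamburd method. We write $\ell^2_0$ for the functions of mean zero.

\begin{lem}\label{inverse}
There is an absolute $\eta>0$ such that, for large $p$ and a probability measure $\nu$, the following hold.
\begin{enumerate}
\item Suppose that $\nu$ lives on $PGL_2(\F_p)$ and that $\nu\{A:Ay=y'\}<p^{-1/10}$ for all $y,y'\in\PP(\Fb)$. Then $\nu$ has norm at most $p^{-\eta}$ on $\ell^2_0(\PP(\F_p))$.
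\item Suppose that $\nu$ lives on the affine group of $\F_p$, that the same inequality holds for all $y,y'\in\F_p$, and that two independent samples have the same slope with probability at most $p^{-3/4}$. Then $\nu$ has norm at most $p^{-\eta}$ on $\ell^2_0(\F_p)$.
\end{enumerate}
\end{lem}

\begin{proof}
We use the weighted Balog--Szemer\'edi--Gowers lemma \cite[\S1.4]{T}. It states that if $\mu$ is a symmetric probability measure, $K\ge2$ and $\|\mu*\mu\|_2>K^{-1}\|\mu\|_2$, then there is a $K^{O(1)}$-approximate group $B$ with $|B|\le K^{O(1)}\|\mu\|_2^{-2}$ and $\mu(aB)\ge K^{-O(1)}$ for some $a$.

Let $\mathcal G$ be the group and $\pi$ the irreducible representation in question. Suppose that $\|\pi(\nu)\|>p^{-\eta}$. Fix a small $\delta>0$, and put $\nu_0=\check\nu*\nu$ and $\nu_{j+1}=\nu_j*\nu_j$, where $\check\nu(A)=\nu(A^{-1})$. For some $j\le2/\delta$ we have $\|\nu_{j+1}\|_2>p^{-\delta}\|\nu_j\|_2$. If $\eta$ is small in terms of $\delta$, Plancherel's formula gives $\|\nu_j\|_2^2\ge p^{-\delta}\dim\pi/|\mathcal G|$. Since $\nu_j$ is an average of left translates of $\nu$, we obtain a $p^{O(\delta)}$-approximate group $B$ and an element $a$ with
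$$|B|\le p^{O(\delta)}|\mathcal G|/\dim\pi,\qquad \nu(aB)\ge p^{-O(\delta)}.$$

In case (1), $B$ is covered by two translates of $B_0=B^2\cap PSL_2(\F_p)$, and $|B_0^3|\le p^{O(\delta)}|B_0|\le p^{2+O(\delta)}$. By \cite{H}, a generating set of size at most $p^{5/2}$ satisfies $|B_0^3|\gg|B_0|^{1+c}$. So either $|B_0|\le p^{O(\delta)}$ or $B_0$ lies in a proper subgroup. By Dickson's classification, a proper subgroup has a subgroup of index at most $60$ that fixes a point of $\PP(\Fb)$. Either way the hypothesis fails if $\delta$ is small.

In case (2), $|B|\le p^{1+O(\delta)}$, and by Cauchy--Schwarz $B$ contains at least $p^{3/4-O(\delta)}$ slopes. If two elements of $B$ do not commute, then $B^4$ contains a nontrivial translation. Conjugating it by $B$ and multiplying by $B$ gives $|B^7|\ge p^{3/2-O(\delta)}$, which is too large. So $B$ is commutative and fixes a point of $\F_p$, again contradicting the hypothesis.
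\end{proof}

\subsection{Character sums}
We need Weil's bound in two forms; see \cite{D}. In both, $x$ runs over the points of $\F_p$ where the summand is defined.

If $t\in\F_p(x)$ has degree $e$ with $0<e<p$, then $\sum_x\exp(2\pi it(x)/p)\ll e\sqrt p$.

Let $\mathbb T$ be a one-dimensional torus over $\F_p$, let $\chi$ be a character of $\mathbb T(\F_p)$ of order $d$, and let $a$ be a rational map from $\PP$ to $\mathbb T$ over $\F_p$. Over $\Fb$, regard $a$ as a rational function, of degree $e$. If its divisor is not divisible by $d$, then $\sum_x\chi(a(x))\ll e\sqrt p$.

\section{The growth of singular fibres}\label{growth}

\subsection{Local cocycles}
Let $\G$ be admissible. Its base group is nonamenable by the Tits alternative, and it acts on $\PP(\Qb)$ with solvable stabilizers. Hence, after increasing $\rho<1$ if necessary, $\|T\|\le\rho$ on $\ell^2(\PP(\Qb))$.

Suppose that $F$ acts orthogonally on a Hilbert sum $\cH=\bigoplus_{x\in\PP(\Qb)}\cH_x$, with $\g\cH_x=\cH_{\g x}$. Taking norms in each summand shows that $\|T\|\le\rho$ on $\cH$. A \emph{local cocycle} is a map $b=(b_x)_x:F\to\cH$ such that
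$$b(\g\delta)=b(\delta)+\delta^{-1}b(\g)$$
and $b(s)$ is supported on $\Sigma$ for every letter $s$.

Here is the main example. Let $\mathcal T_x$ be the Bruhat--Tits tree of $PGL_2$ over the completion of $\Qb(x)$ at the point $x$, and let $o_x$ be its standard vertex. Each $\g$ gives an isometry $\mathcal T_x\to\mathcal T_{\g x}$, and the distance from $o_x$ to $\g^{-1}o_{\g x}$ is $\ell_x(\g)$. Let $\cH_x$ be the space of square-summable flows on the edges of $\mathcal T_x$, and let $b_x(\g)$ be the unit flow along this path. This \emph{degree cocycle} satisfies
$$\|b_x(\g)\|^2=\ell_x(\g),\qquad \|b(\g)\|^2=2\deg\g.$$

\begin{lem}\label{sub}
The commutator subgroup of an admissible group $\G$ contains an admissible group. If $\G$ preserves no pair of sections over $\Qb$, this subgroup may be chosen with the same property.
\end{lem}

\begin{proof}
Choose a finitely generated $\Lambda\subset[\G,\G]$ whose base group is free and nonabelian. The degree cocycle defines an affine isometric action of $\G$ on $\cH$. Since $\Lambda$ has no nonzero invariant vector, it has at most one fixed point. Suppose that every finitely generated group between $\Lambda$ and $[\G,\G]$ has bounded degree. Then each has a fixed point, so $[\G,\G]$ has exactly one. By normality $\G$ fixes it, and the degrees on $\G$ are bounded. This is a contradiction, so we may take $\Lambda$ admissible.

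A group that permutes three or four sections has bounded degree, since $A_\g$ is determined by the images of three sections. So $\Lambda$ preserves at most one pair. The same argument, with invariant pairs in place of fixed points, proves the second claim.
\end{proof}

The proof of the next lemma uses the standard passage to a harmonic cocycle.

\begin{lem}\label{linear}
If $b$ is an unbounded local cocycle, there is a $c_1>0$ such that
$$\E\,\#\{x:b_x(w_R)\ne0\}\ge c_1R\qquad\text{for all large }R.$$
\end{lem}

\begin{proof}
Since $1-T$ is invertible, there is a $v\in\cH$ such that the cocycle $b'(\g)=b(\g)+\g^{-1}v-v$ satisfies $\E\,b'(\sigma_1)=0$. It is nonzero because $b$ is unbounded. Now $b'(w_R)=\sum_jw_{j-1}^{-1}b'(\sigma_j)$ is a martingale, so $\E\|b'(w_R)\|^2=R\,\E\|b'(\sigma_1)\|^2$. Hence $\E\sum_x\|b_x(w_R)\|^2\gg R$ for large $R$.

On the other hand $\|b_x(w_R)\|\ll N_x$, where $N_x=\#\{j<R:w_jx\in\Sigma\}$. Expanding the fourth power and using $\Pr(w_lx=x')\le\rho^l$, we get $\E\sum_xN_x^4\ll R$. The claim follows from Cauchy--Schwarz.
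\end{proof}

\subsection{A spectral gap for sparse configurations}
From here to the end of Section~\ref{loops}, the group is admissible and special.

\begin{prop}\label{sparse}
Let $b$ be an unbounded local cocycle. There are $R\ge1$ and $c>0$ with the following property for large $p$. Let $X$ be an $F$-set, and let each $\phi\in X$ have a finite set $\supp\phi\subset\PP(\Fb)$ attached to it. Assume that
\begin{enumerate}
\item[(i)] if $s$ is a letter and $x\notin\bar\Sigma$, then $x\in\supp\phi$ if and only if $sx\in\supp s\phi$;
\item[(ii)] if $u$ has length at most $R$ and $b_x(u)\ne0$, then $\bar x\in\supp\phi$ or $u\bar x\in\supp u\phi$.
\end{enumerate}
Then $\langle Tf,f\rangle\le(1-c)\|f\|^2$ for every $f\in\ell^2(X)$ that vanishes outside
$$X'=\{\phi:|\supp\phi|\le(\log p)^3\}.$$
In particular, if all words of length at most $n$ keep $\phi$ in $X'$, then $\Pr(w_n\phi=\phi')\le(1-c)^n$ for every $\phi'$.
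\end{prop}

\begin{proof}
Put $K=|\Sigma|$ and $\epsilon=c_1/(20K)$, with $c_1$ as in Lemma~\ref{linear}. We shall take $R_0$ large in terms of $\epsilon$, and then $R$ large in terms of $R_0$. Let $m\asymp\sqrt{\log p}$ be a multiple of $R$. Call an event \emph{rare} if its probability is at most $e^{-c'm}$ for some constant $c'>0$. We claim that, uniformly for $\phi\in X'$, the event
\begin{equation}\label{drop}
|\supp w_m\phi|\le|\supp\phi|
\end{equation}
is rare.

We say that $x\in\PP(\Fb)$ \emph{visits} at time $j$ if $0\le j<m$ and $w_jx\in\bar\Sigma$. At most $K$ points visit at each time. Divide the times into blocks $[iR,(i+1)R)$, and put $u_i=w_{(i+1)R}w_{iR}^{-1}$. Call $(x,i)$ \emph{active} if $w_{iR}x$ is the reduction of a point where $b(u_i)$ is nonzero. In that case $x$ visits during block $i$. For large $p$, reduction is injective on the finitely many points concerned. The $u_i$ are independent, so by Lemma~\ref{linear} and Hoeffding's inequality there are at least $c_1m/2$ active pairs, outside a rare event.

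A \emph{long return} is an interval $[j,j']$ of length at least $R_0$ such that some point visits at both $j$ and $j'$. Call a time \emph{bad} if
\begin{enumerate}
\item[(a)] a point of $\supp\phi$ visits at that time; or
\item[(b)] it is an endpoint of a long return; or
\item[(c)] it is within $R_0$ of a multiple of $R$.
\end{enumerate}

By \eqref{hit}, the probability of a time of type (a) after $\epsilon m$ is at most $mK(\log p)^3(\rho^{\epsilon m}+1/p)$. This event is rare.

Again by \eqref{hit}, a given interval of length $l\le m$ is a long return with probability at most $2K^2\rho^l$. These events are independent for disjoint intervals. Suppose that there are more than $\epsilon m$ times of type (b). Then the long returns cover a set of length at least $\epsilon m/2$. By Vitali's lemma, a disjoint subfamily has total length at least $\epsilon m/6$. The probability of this is at most
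$$\rho^{\epsilon m/12}\Big(1+2K^2\sum_{l\ge R_0}\rho^{l/2}\Big)^m,$$
so it is rare once $R_0$ is large. Finally, there are at most $\epsilon m$ times of type (c) once $R$ is large. Thus outside a rare event there are at most $4\epsilon m$ bad times.

Let $(x,i)$ be active, and suppose that $x$ visits during block $i$ at a time that is not bad. Then $x\notin\supp\phi$, and $x$ visits in no other block. Using (i) before and after the block, and (ii) on the block, we find that $w_mx\in\supp w_m\phi$. This gives at least $c_1m/2-4K\epsilon m$ new points. By (i), a point of $\supp\phi$ can be lost only if it visits, so at most $4K\epsilon m$ points are lost. Since $8K\epsilon<c_1/2$, the claim follows.

Let $D$ be the part of the matrix of $T^m$ on $X'\times X'$ given by the transitions that satisfy \eqref{drop}. Its row sums are at most $e^{-c'm}$ and its column sums are at most $1$. So $\|D\|\le e^{-c'm/2}$ by Schur's test. As $T^m$ is symmetric, its entries on $X'\times X'$ are at most those of $D+D^*$. For a unit vector $f$ as in the statement, the positivity of $T$ now gives
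$$\langle Tf,f\rangle^m\le\langle T^mf,f\rangle\le2e^{-c'm/2}.$$
This proves the first assertion. For the second, take the $n$-th power of the compression of $T$ to $\ell^2(X')$.
\end{proof}

\section{The action on curves}\label{curves}

\subsection{Exceptional sections}
By a \emph{multisection} we mean an irreducible curve in $\PP\times\PP$ over $\Fb$ whose equation has degree $1$ or $2$ in $y$. Its \emph{height} is the degree of the equation in $x$. For a section, this is the degree of the morphism. The group acts on multisections by strict transform, and a letter changes the height by $O(1)$.

We call a multisection \emph{exceptional} if its orbit has at most two members, one of which has height at most $H$. The set of exceptional multisections is stable under the group and under Frobenius.

\begin{prop}\label{sections}
There is a $c>0$ such that the following hold for large $p$.
\begin{enumerate}
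\item For $n\le H$, the reduction of $w_n$ equals any given birational map with probability at most $(1-c)^n$.
\item There are at most two exceptional multisections, and they are sections.
\item If $Z$ is not exceptional, and both $n$ and the height of $Z$ are $O(\log p)$, then $\Pr(w_nZ=Z')\le(1-c)^n$ for every $Z'$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $X$ be the set of ordered triples of distinct multisections. The union of a triple has some degree $e\ge3$ in $y$. Define its support to be the set of $x$ over which the union has fewer than $e$ points. These are the zeros of a discriminant, so a triple with heights $O(H)$ has support of size $O(H)$.

We apply Proposition~\ref{sparse} with the degree cocycle. Condition (i) is clear. For (ii), suppose that $\bar x\notin\supp\phi$ and $u\bar x\notin\supp u\phi$. Then $A_u$ takes three formal branches with distinct values at $\bar x$ to three branches with distinct values. So it is not singular at $\bar x$. For large $p$ and $u$ of bounded length, this implies $\ell_x(u)=0$.

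Part (1) follows by taking $\phi$ to be a triple of constant sections.

The proposition also shows that there is no nonempty finite invariant set of triples with heights $O(H)$. So there are at most two exceptional multisections, and no orbit of size three has heights $O(H)$. Suppose that an exceptional multisection has degree $2$ in $y$. Its normalization is branched over a nonempty set of $O(H)$ points. The union of these sets over the orbit is $G$-invariant and has fewer than $p$ points, which is impossible. This proves (2).

For (3), let $f\ge0$ be a unit vector supported on nonexceptional multisections of height at most $H$. It suffices to show that $\delta=\cE(f)$ is bounded below. The restriction of $f^{\otimes3}$ to $X$ has energy $O(\delta)$, and so has squared norm $O(\delta)$. In other words, three independent samples from the measure $f^2$ are distinct with probability $O(\delta)$. If $\delta$ is small, some $Z$ therefore has $f(Z)^2\ge0.3$. Every curve within three steps of $Z$ then has $f^2>1/4$. So the orbit of $Z$ has at most three members. Size three was excluded above, and in the other cases $Z$ is exceptional. This is a contradiction.
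\end{proof}

\subsection{The multiplier of a fixed section}
Suppose that the group fixes a section $Z$ modulo $p$. Let $N$ be the line bundle on the $x$-line formed by the vertical tangent lines along $Z$. Differentiating $A_w$ in $y$ gives a rational map $N\to g_w^*N$, whose divisor we denote by $\beta(w)$. We have
$$\beta_x(\g\delta)=\beta_x(\delta)+\beta_{\delta x}(\g),\qquad|\beta_x(\g)|\le\ell_x(\g).$$
To see the inequality, choose regular local coordinates in which $Z$ is $y=\infty$. Then $A_\g$ is triangular, and $\ell_x$ and $\beta_x$ are the sum and the difference of the orders of its diagonal entries. When $g_w=1$, the derivative is a rational function $a_w$, the \emph{multiplier}, and $\dv a_w=\beta(w)$.

\begin{lem}\label{multiplier}
There are constants $d_0$ and $c>0$, independent of $p$ and $Z$, such that one of the following holds.
\begin{enumerate}
\item[(A)] For all $d\ge d_0$ and $n\le H$ we have $\Pr(\beta(w_n)\equiv0\bmod d)\le(1-c)^n$.
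\item[(B)] There is a divisor $D$ with $\sum_x|D_x|=O(1)$ such that $\beta(w)=g_w^*D-D$ for all $w$.
\end{enumerate}
\end{lem}

\begin{proof}
Each $\beta(s_i)$ is the reduction of an integer-valued function $b(s_i)$ on $\Sigma$ with $|b_x(s_i)|\le\ell_x(s_i)$. Since $F$ is free, these extend to a local cocycle $b$ with values in $\ell^2(\PP(\Qb))$, whose reduction is $\beta$. It belongs to a finite list that does not depend on $p$ or $Z$.

Suppose that $b$ is unbounded. Let $X$ be the set of finitely supported functions $\phi:\PP(\Fb)\to\Z/d\Z$, with the usual support and the action $(\g\phi)(\g x)=\phi(x)+\beta_x(\g)$. Condition (i) of Proposition~\ref{sparse} holds. So does (ii), once $d$ exceeds $|b_x(u)|$ for all $x$ and all $u$ of length at most $R$. Taking $\phi=\phi'=0$ gives (A).

If $b$ is bounded, then $b(\g)=\g^{-1}v-v$ for some $v\in\ell^2(\PP(\Qb))$. Modulo $\Z$, the function $v$ is constant on orbits, and these are infinite. Hence $v$ is integer-valued and finitely supported. Its reduction gives (B).
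\end{proof}

\section{Random loops}\label{loops}

Fix $n=\lceil C\log p\rceil$, where $C$ is so large that \eqref{mix} holds and
\begin{equation}\label{choice}
(1-c)^n\le p^{-6}
\end{equation}
for the constants $c$ of Section~\ref{curves}. Let $g\in G$ be distributed as $\tilde g_{w_n}$. Given $g$, let $w,w',w''$ be independent copies of $w_n$, conditioned to have image $g$. We call $u=w^{-1}w'$ a \emph{random loop}. It satisfies $\tilde g_u=1$, and by \eqref{mix}
\begin{equation}\label{looplaw}
\Pr(u\in B)\le2p^3\Pr(w_{2n}\in B)\qquad(B\subset F).
\end{equation}

The same word $u$ is a loop at every point of every $G$-set. This allows us to average its holonomy over the base point.

\begin{lem}\label{lift}
Let $\Omega$ be a transitive $G$-set. Let $F$ act on the vector-valued functions on $\Omega$ through a unitary cocycle $U(w,z)$, and put $M(z,g)=\E\,[U(w,z)\mid g]$. Then
$$\|T\|^{2n}\le2\,\E_{z\in\Omega}\,\E_g\|M(z,g)\|^2.$$
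If $U$ is scalar, the right-hand side equals $2\,\E_u\,\E_{z\in\Omega}\,U(u,z)$.
\end{lem}

\begin{proof}
We have $(T^nf)(z)=\E_g\,M(z,g)^*f(gz)$. By Cauchy--Schwarz and \eqref{mix},
$$\|(T^nf)(z)\|^2\le\E_g\|M(z,g)\|^2\cdot\frac{2\|f\|^2}{|\Omega|}.$$
Now sum over $z$ and use that $T$ is self-adjoint. The last claim holds because $U(u,z)=U(w,z)^{-1}U(w',z)$.
\end{proof}

Now take any modification of the action on $V_p$. Let $\nu_{x,g}$ be the law, given $g$, of the fibre map of $w$ over $x\in\PP(\F_p)$. Call $(x,g)$ \emph{concentrated} if there are $y,y'\in\PP(\Fb)$ such that $(x,y)$ lies on no exceptional section and
$$\nu_{x,g}\{A:Ay=y'\}\ge p^{-1/10}.$$

\begin{lem}\label{spread}
For $x$ uniform and independent of $g$, the pair $(x,g)$ is concentrated with probability at most $p^{-1/2}$.
\end{lem}

\begin{proof}
Let $\theta$ be this probability, and put $v=w^{-1}w''$. With probability at least $\theta p^{-3/10}$, the fibre maps of $u$ and $v$ over $x$ have a common fixed point off the exceptional sections. We show that this event has probability $O(nH/p)$, which suffices.

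We may discard the $O(nH)$ values of $x$ whose paths under the three words meet a singular or modified fibre. By \eqref{looplaw}, \eqref{choice} and Proposition~\ref{sections}(1), we may assume that neither $u$ nor $v$ reduces to the identity. Their fixed points then lie on curves of bidegree $(O(n),2)$. Each of these consists of $O(n)$ vertical lines and at most two multisections. We discard the values of $x$ on the vertical lines.

Let $Z$ be a nonexceptional multisection in the fixed curve of $u$. If it also lies in the fixed curve of $v$, then $w''Z=wZ$. Given $w$ and $w'$, this has probability at most $2p^3\cdot p^{-6}$, by \eqref{mix} and Proposition~\ref{sections}(3). In the remaining case the common fixed point lies on two distinct multisections of height $O(n)$. By B\'ezout's theorem this leaves $O(n)$ values of $x$.
\end{proof}

\section{Proofs of the main theorems}\label{proofs}

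Let $\G$ be admissible. By Lemma~\ref{sub} we may choose admissible groups
$$\G_1\subset[\G,\G],\qquad \G_2\subset[\G_1,\G_1].$$
Under the hypothesis of Theorem~\ref{T2} we choose $\G_1$ so that it preserves no pair of sections. We make $\G_1$ special by choosing lifts. We write the generators of $\G_2$ as products of commutators in the free group of $\G_1$, and give them the corresponding lifts. The preceding sections apply to both groups. From now on, ``exceptional'' refers to $\G_1$.

\begin{prop}\label{main}
For large $p$ there is a subspace $W\subset\ell^2(V_p)$ of bounded dimension such that the form $\cE$ of $\G$ satisfies
\begin{equation}\label{poincare}
\dist(f,W)^2\ll\cE(f)+Hp^{-1}\|f\|^2\qquad(f\in\ell^2(V_p)).
\end{equation}
If there is no exceptional section, $W$ consists of the constants. If there is exactly one, say $Z$, then $W$ is spanned by $1$ and $1_{Z(\F_p)}$.
\end{prop}

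\begin{proof}
By Lemma~\ref{compare}, it suffices to prove $\dist(f,W)^2\ll\cE'(f)$ for a modification of the action of $\G_1$ or $\G_2$. Since $n=O(\log p)$, any bound $\|T\|^{2n}\le p^{-\eta'}$ with a fixed $\eta'>0$ keeps $\|T\|$ away from $1$. We then say that there is a gap. By Proposition~\ref{sections}(2) there are three cases.

\medskip
\emph{No exceptional section.} We use $\G_1$. Split $\ell^2(V_p)$ into the functions of $x$ and the functions with mean zero on each fibre. On the first space there is a gap off the constants, by Section~\ref{prelim}. On the second, Lemmas~\ref{lift}, \ref{spread} and \ref{inverse}(1) give
$$\|T\|^{2n}\le2(p^{-1/2}+p^{-2\eta}).$$

\medskip
\emph{Two exceptional sections.} We use $\G_2$, which fixes both. The pair is stable under Frobenius. So an element of $PGL_2(\F_p(x))$ of degree $O(H)$ takes it to a pair of constant sections, rational or conjugate over $\F_{p^2}$. We relabel the fibres by this element, arbitrarily where it is singular. The $A_w$ then take values in a fixed torus $\mathbb T$ over $\F_p$, and when $g_w=1$ we may identify $A_w$ with its multiplier $a_w$. After a modification, all the fibre maps lie in $\mathbb T(\F_p)$.

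Suppose that alternative (B) of Lemma~\ref{multiplier} holds. Then $a_w$ is a constant in $\F_{p^2}^\times$ whenever $g_w=1$. So the reduction of $\G_2$ has at most $p^5$ elements. This contradicts Proposition~\ref{sections}(1) and \eqref{choice}. Hence (A) holds.

Decompose the functions on the fibre under the cyclic group $\mathbb T(\F_p)$. Each character $\chi$ occurs at most three times, and gives a scalar cocycle over $\PP(\F_p)$. Suppose that $\chi$ has order $d\ge d_0$. By (A) and \eqref{looplaw}, the divisor of $a_u$ is divisible by $d$ with probability at most $1/p$. Otherwise Weil's bound applies to $\sum_x\chi(a_u(x))$. Lemma~\ref{lift} gives
$$\|T\|^{2n}\ll p^{-1}+np^{-1/2}+nHp^{-1},$$
so there is a gap.

Boundedly many characters remain. We claim that each of their scalar Laplacians has at most one eigenvalue below a small constant $\delta$. If not, there is a two-dimensional space on which $\cE'(f)\le\delta\|f\|^2$. The function $|f|$ has no more energy than $f$. So expansion in the base gives
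$$\E_x|f(x)|\ge(1-O(\delta))\big(\E_x|f(x)|^2\big)^{1/2}$$
for all $f$ in this space. But if we average over its unit sphere, then for each $x$
$$\E_f|f(x)|=\tfrac{2\sqrt2}{3}\big(\E_f|f(x)|^2\big)^{1/2}.$$
These are incompatible for small $\delta$. We let $W$ be spanned by a lowest eigenvector in each remaining summand.

\medskip
\emph{One exceptional section.} The section $Z$ is fixed by $\G_1$ and is defined over $\F_p$. A change of the coordinate $y$ of degree $O(H)$ takes it to $y=\infty$. Where this change is singular, we use any relabelling that sends $Z(x)$ to $\infty$. Now
$$A_w(x)y=m_w(x)y+t_w(x),$$
and after a modification all the fibre maps are affine. The space $\ell^2(V_p)$ is the sum of two copies of $\ell^2(\PP(\F_p))$ and the space $\mathcal L$ of functions with values in $\ell^2_0(\F_p)$. The constants in the first two summands span $W$. So we need a gap on $\mathcal L$. We apply Lemma~\ref{multiplier} to $\G_1$.

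Suppose that (A) holds. Then $m_u=a_u^{-1}$ is nonconstant, of degree $O(n)$, except with probability at most $1/p$. So on average over $(x,g)$, two samples from $\nu_{x,g}$ have the same slope with probability $O(nH/p)$. By Markov's inequality and Lemma~\ref{spread}, the hypotheses of Lemma~\ref{inverse}(2) hold outside a set of pairs of probability $O(p^{-1/5})$. Lemma~\ref{lift} gives the gap.

Suppose that (B) holds. Taking the change of coordinate into account, we have $\dv m_w=g_w^*D'-D'$ with $\sum_x|D'_x|=O(H)$. The difference between $D'$ and its Frobenius conjugate is $G$-invariant and is supported on fewer than $p$ points. So it vanishes, and $D'=k\cdot\infty+\dv h$ with $k\in\Z$ and $h\in\F_p(x)^\times$ of degree $O(H)$. After replacing $y$ by $y/h(x)$ we have
$$m_w(x)=\kappa(w)\,j(\tilde g_w,x)^k,\qquad j\Big(\begin{pmatrix}*&*\\c&d\end{pmatrix},x\Big)=cx+d,$$
with constants $\kappa(w)\in\F_p^\times$. Both $m$ and $j$ are cocycles, so $\kappa$ is a character. We pass to $\G_2$, on which it is trivial.

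Extend $j$ to a cocycle on $G\times\PP(\F_p)$ by $ge_x=j(g,x)e_{gx}$, where $e_x=(x,1)^T$ and $e_\infty=(1,0)^T$. After a modification, the slopes are $j^k$ on every fibre. The Fourier transform in $y$ identifies $\mathcal L$ with $\ell^2(\PP(\F_p)\times\F_p^\times)$. The action becomes
$$(x,\xi)\mapsto(gx,\ \xi j(g,x)^{-k}),$$
twisted by a scalar cocycle $U$. The $G$-orbits are the sets $\PP(\F_p)\times\xi_0(\F_p^\times)^k$. For a loop $u$ and all but $O(nH)$ values of $x$,
$$U(u,(x,\xi))=\exp(-2\pi i\,\xi t_u(x)/p).$$
The function $t_u$ has degree $O(H)$. By Proposition~\ref{sections}(1) and \eqref{looplaw}, it is constant with probability at most $2p^3\cdot p\cdot p^{-12}$. Otherwise Weil's bound applies to the sum over $x$, for each $\xi$. On every orbit, Lemma~\ref{lift} therefore gives $\|T\|^{2n}\ll Hp^{-1/2}$. This completes the last case.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
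For large $p$, \eqref{poincare} gives $\cE(f)\gg\|f\|^2$ on $W^\perp$. Since $\cE(f)=\langle\Delta_pf,f\rangle$, the theorem follows from the minimax principle.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
We first show that for large $p$ there are not two exceptional sections. Suppose that $Z,Z'$ are such sections, and let $\iota(x)$ be their intersection multiplicity over $x$. In the tree at $x$, now taken over $\Fb$, this is the distance from $o_x$ to the line joining the ends $Z$ and $Z'$. Hence $|\iota(sx)-\iota(x)|\le\ell_x(s)$ for each letter $s$ of $\G_1$. So $\iota$ has bounded energy.

The function $\iota$ is supported on $O(H)$ points, and each $G$-orbit has more than $p$ points. The spectral gap in the base therefore gives $\sum_x\iota(x)^2=O(1)$. But $\sum_x\iota(x)$ is the sum of the heights of $Z$ and $Z'$, so these heights are bounded. The existence of an invariant pair with bounded heights is a first-order statement about algebraically closed fields. If it held for infinitely many $p$, it would hold over $\Qb$, contrary to the choice of $\G_1$.

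Thus $W$ is spanned by $1$ and at most one function $1_{Z(\F_p)}$, where $|Z(\F_p)|=p+1$. If $2p\le|Y|\le|V_p|/2$, then at least a third of $Y$ lies off $Z$, and so $\dist(1_Y,W)^2\gg|Y|$. Part (1) follows from \eqref{poincare}.

Part (2) is immediate if there is no exceptional section. Otherwise $Z$ has height at most $H$, so by hypothesis some generator $s_i$ of $\G$ moves it. The sections $Z$ and $s_iZ$ meet in $O(H)$ points, whence $\cE(1_{Z(\F_p)})\gg p$. Let $f\perp1$, and write
$$f=\alpha\Big(1_{Z(\F_p)}-\frac1{p+1}\Big)+f',\qquad f'\perp W.$$
Then $|\alpha|^2p\ll\cE(f)+\|f'\|^2$. With \eqref{poincare} this gives $\|f\|^2\ll\cE(f)$.
\end{proof}

\section{An example}\label{ex}

We check that Theorem~\ref{T2}(2) applies to the maps \eqref{example}. Their base group is the free group of Sanov. The matrix $A_{s^n}$ is the product of the matrices
$$\begin{pmatrix}x+2j&1\\1&0\end{pmatrix},\qquad 0\le j<n.$$
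Its determinant is $\pm1$ and its upper left entry has degree $n$. So $\deg s^n=n$ and the group is admissible.

If the group preserved a pair of sections over $\Qb$, each of them would be fixed by $s^2$ and $t^2$. A section fixed by $t^2$ is constant, and $s^2$ fixes no constant section. Modulo $p$, the map $x\mapsto x/(2x+1)$ has order $p$. So a section fixed by $t$ is constant or has degree at least $p$, and $s$ fixes no constant section. Both hypotheses hold, and the graphs are expanders.

In general we do not know whether an admissible group with no fixed section over $\Qb$ can fix a section of degree at most $(\log p)^2$ modulo $p$ for infinitely many $p$. If it cannot, the hypothesis of Theorem~\ref{T2}(2) can always be checked in characteristic zero.

\end{document}
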